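\documentclass[11pt,letterpaper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sw}{\mathsf w}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DM}{DM}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
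\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Real nearby cycles and weight-monodromy]{A real realization of nearby cycles and the weight-monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wear proved Deligne's weight-monodromy conjecture for set-theoretic complete intersections in abelian varieties over a $p$-adic field. We extend this to zero loci of arbitrary ample vector bundles, and to other ambient varieties, including products of arbitrary surfaces. For every smooth subvariety of an abelian variety, we prove the conjecture with coefficients in almost all torsion local systems of rank one coming from the abelian variety. We also show that the full conjecture holds if Chow motives without cohomology vanish in characteristic $0$. The method is to degenerate $\ell$-adic cohomology to a theory with real coefficients in which the conjecture always holds, and then to compare Betti numbers.
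\end{abstract}

\maketitle

\section{Introduction}

\subsection{The weight-monodromy conjecture}

Fix a finite extension $k$ of $\Q_p$ and a prime $\ell\neq p$. For a smooth proper variety $X$ over $k$, put $H^i(X)=H^i_{\text{\'et}}(X_{\overline k},\Q_\ell)$. This space is filtered by Frobenius weights, and we write $H^{i,w}(X)$ for the graded piece of weight $w$. Inertia gives a monodromy operator $N$, which lowers weights by $2$. We trivialize Tate twists in cohomology throughout.

\begin{conjecture}[Deligne, \cite{Del71}]\label{conj}
The map $N^j:H^{i,i+j}(X)\to H^{i,i-j}(X)$ is an isomorphism for all $i,j\geq0$.
\end{conjecture}

The statement is unchanged by finite extensions of $k$, so it makes sense for varieties over $\overline k$. Its analogue in equal characteristic is a theorem \cite{Del80,Ito1}. In mixed characteristic it is known for $i\leq2$ \cite{RZ,dJ} and for quotients of Drinfeld spaces \cite{Ito2}. Recent preprints treat hyper-K\"ahler varieties \cite{IZ} and semistable varieties whose logarithmic special fiber lifts to characteristic $0$ \cite{Nak}. Closest to this paper are the theorems of Scholze \cite{Sch} and Wear \cite{Wear}, which cover smooth set-theoretic complete intersections in smooth projective toric varieties and in abelian varieties, respectively. Both proofs tilt the ambient variety to characteristic $p$ and approximate one hypersurface at a time. Our goal is to go beyond complete intersections, and beyond ambient varieties that can be tilted.

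Let $E$ be a vector bundle on a smooth projective variety $X$. By a \emph{smooth zero locus} of $E$ we mean a smooth closed subvariety of pure codimension $\rk E$ which is set-theoretically the vanishing locus of a section of $E$.

\begin{theorem}\label{thm:A}
Let $A$ be an abelian variety over $k$, and let $Y\subset A$ be a geometrically connected smooth zero locus of a vector bundle $E$. Suppose that either
\begin{enumerate}
\item $E$ is ample, or
\item $E=E'\oplus L_1\oplus\dots\oplus L_r$, where $E'$ is zero or ample and globally generated, and the $L_j$ are arbitrary line bundles.
\end{enumerate}
Then $Y$ satisfies Conjecture \ref{conj}.
\end{theorem}

Wear's theorem is the case $E'=0$ of (2), and Example \ref{ex} shows that the extension is strict. If we allow a twist, no hypothesis on the subvariety is needed. A character $\chi:A[n](\overline k)\to\Qlb^\times$ defines a rank one local system $\mathcal L_\chi$ on $A$ over a finite extension of $k$.

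\begin{theorem}\label{thm:B}
Let $Y$ be any smooth closed subvariety of an abelian variety $A$ of dimension $g$ over $k$. There is a constant $c$ with the following property. For every $n\geq1$, and for all but at most $cn^{2g-2}$ of the $n^{2g}$ characters $\chi$ of $A[n](\overline k)$, the conclusion of Conjecture \ref{conj} holds for all the groups $H^i(Y_{\overline k},\mathcal L_\chi)$.
\end{theorem}

The ambient variety can also be changed.

\begin{theorem}\label{thm:C}
Let $\mathcal C$ be the smallest class of smooth projective varieties over $\overline k$ such that:
\begin{enumerate}
\item $\mathcal C$ contains all curves, surfaces and abelian varieties, and all varieties with a smooth projective integral model;
\item $\mathcal C$ is closed under products, projective bundles, blow-ups with center in $\mathcal C$, and images under surjective morphisms of smooth projective varieties;
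\item if $X\in\mathcal C$, then every smooth zero locus of an ample vector bundle on $X$ is in $\mathcal C$.
\end{enumerate}
Then every member of $\mathcal C$ satisfies Conjecture \ref{conj}.
\end{theorem}

For example, this covers all smooth complete intersections of ample divisors in a product of surfaces, whatever their reduction.

We do not prove Conjecture \ref{conj} in general; see Remark \ref{rem:gap}. We do reduce it to a statement about cycles in characteristic $0$. For $X$ smooth and projective, let $b^+$ and $b^-$ be the sums of its even and odd Betti numbers. Let $\lambda$ be the rectangular partition with $b^++1$ rows and $b^-+1$ columns. Applying the Schur functor $\mathbb S_\lambda$ to the rational Chow motive of $X_{\overline k}$ gives a motive $\mathbb S_\lambda h(X)$ with no cohomology.

\begin{theorem}\label{thm:D}
If $\mathbb S_\lambda h(X)=0$, then $X$ satisfies Conjecture \ref{conj}. In particular, the conjecture holds when $h(X)$ is finite-dimensional in the sense of Kimura. It holds for all smooth proper varieties if every Chow motive over $\overline k$ with no cohomology is zero.
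\end{theorem}

\subsection{Saito's approach via positivity}

For a semistable degeneration over $\mathbb C$, weight-monodromy follows from the Hodge--Riemann relations on the strata of the special fiber, by an argument of M.~Saito and Deligne \cite{Sai88,GN}. Saito observed that the same argument would work in mixed characteristic under Grothendieck's standard conjectures \cite{Sai00}. Ito \cite{Ito2} carried it out for quotients of Drinfeld spaces.

We run this argument in a modified cohomology theory. The hard Lefschetz theorem, applied to projective bundles over high powers of a variety, forces the Hodge--Riemann relations to hold once we specialize scalars to $\R$ and discard numerically trivial correspondences. Doing this to nearby cycles gives a cohomology theory $W$ for varieties over $\overline k$, in which weight-monodromy is always true.

Specialization can lower the ranks of differentials, so $W^i(X)$ might be larger than $H^i(X)$. Let $\delta_i(X)\geq0$ be the difference of their dimensions. The key estimate is
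\begin{equation}\label{eq:key}
\sum_{j\geq1}\dim\ker\bigl(N^j:H^{i,i+j}(X)\to H^{i,i-j}(X)\bigr)\leq\delta_{i-1}(X).
\end{equation}
We show that $W$ satisfies the Lefschetz hyperplane theorem. This lets us control the right side of \eqref{eq:key} from the geometry of the generic fiber alone.

\subsection{Outline}

Section \ref{sec:background} recalls what we need about Lefschetz modules and motivic nearby cycles. Section \ref{sec:positivity} establishes the positivity statement over $\overline{\mathbb F}_p$. In Section \ref{sec:W} we construct $W$, prove \eqref{eq:key}, and prove the Lefschetz theorems for $W$. The four theorems above are deduced in Section \ref{sec:WM}.

\section{Background on Lefschetz modules and nearby cycles}\label{sec:background}

This section fixes conventions and states the results that we import.

\subsection{Lefschetz modules}

Let $V=\bigoplus_{i=0}^{2e}V^i$ be a finite-dimensional real vector space, concentrated in degrees of one parity. Suppose it has a perfect symmetric pairing $\langle\ ,\ \rangle$ matching $V^i$ with $V^{2e-i}$. A self-adjoint operator $L$ of degree $2$ \emph{polarizes} $V$ if for all $i\leq e$:
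\begin{enumerate}
\item[(HL)] $L^{e-i}:V^i\to V^{2e-i}$ is bijective;
\item[(HR)] $(-1)^{\lfloor i/2\rfloor}\langle x,L^{e-i}x\rangle>0$ for every nonzero $x\in V^i$ with $L^{e-i+1}x=0$.
\end{enumerate}
This is an open condition. In a connected family of operators satisfying (HL), it holds everywhere or nowhere.

Under (HL), $L$ belongs to an $\mathfrak{sl}_2$-triple $(L,h,\Lambda)$ with $h=[L,\Lambda]=i-e$ on $V^i$. For primitive $x\in V^{e-n}$, the Weyl element $\sw\in\mathrm{SL}_2$ sends $L^jx/j!$ to $(-1)^jL^{n-j}x/(n-j)!$. Condition (HR) then says that
\begin{equation}\label{eq:inner}
(x,y)=(-1)^{\lfloor i/2\rfloor}\langle x,\sw y\rangle\qquad(x,y\in V^i)
\end{equation}
is an inner product.

Now let $L$ be any self-adjoint operator of degree $2$. Write $V$ as a direct sum of \emph{strings}, that is, cyclic graded $\R[L]$-modules. The \emph{center} of a string is the average of its lowest and highest degrees. A degree-preserving $L$-linear map between two strings is zero if the target has the larger center. So the sum $P_bV$ of the strings of center at most $e+b$ does not depend on the decomposition. Put $\gr_bV=P_bV/P_{b-1}V$. We have $P_bV\perp P_{b'}V$ for $b+b'<0$. An operator $\eta$ of degree $2$ commuting with $L$ induces maps $\gr_bV\to\gr_{b+2}V$.

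The next result comes from the theory of nilpotent orbits \cite{CKS}; compare \cite{dCM}.

\begin{theorem}[{\cite[Theorems 1.7 and 1.9]{AHL}}]\label{thm:relative}
Let $L$ and $\eta$ be commuting self-adjoint operators such that $tL+\eta$ polarizes $V$ for all $t\geq0$. Then for $b\geq0$ the map $\eta^b:\gr_{-b}V\to\gr_bV$ is bijective. If $y\in\gr_{-b}V^i$ is nonzero and killed by $\eta^{b+1}$ and $L^{e-b-i+1}$, then
\[(-1)^{\lfloor i/2\rfloor}\langle y,\eta^bL^{e-b-i}y\rangle>0.\]
\end{theorem}

\subsection{Nearby cycles and weight complexes}\label{sub:nearby}

Let $\kappa=\overline{\mathbb F}_p$. We write $\DM$ for constructible motives with rational coefficients, and $h$ and $h_c$ for cohomological motives without and with compact support. There is an exact symmetric monoidal functor
\[\Psi:\DM(\overline k)\to\DM(\kappa)\]
with a natural map $N:\Psi\to\Psi(-1)$. The $\ell$-adic realization of $(\Psi M,N)$ is the $\ell$-adic realization of $M$ with its monodromy operator; see \cite[\S\S10--11]{Ayo} and \cite[\S\S1.4--1.5]{BGV}.

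We also use Bondarko's weight complex functor $t:\DM(\kappa)\to K^b(\mathrm{Chow}(\kappa))$, which is exact and symmetric monoidal \cite{Bon10,Aok}. If $F$ is an additive functor from Chow motives to an abelian category, the cohomology of $F(tM)$ can be computed functorially from any tower of weight truncations of $M$ \cite[\S2.1]{Bon21}.

Let $\cX$ be a projective strictly semistable scheme over the integers of a finite extension of $k$, with geometrically connected generic fiber $X$ of dimension $d$. Let $f:X_0\to\operatorname{Spec}\kappa$ be its geometric special fiber. Then $\Psi h(X)=f_*\Upsilon$, where $\Upsilon\in\DM(X_0)$ is the unipotent nearby motive \cite[\S11]{Ayo}. Its realization is the usual complex $R\psi\Q_\ell$. The operator $N$ and the cup product come from maps on $X_0$, and there is a triangle
\begin{equation}\label{eq:triangle}
i^*j_*\one\to\Upsilon\xrightarrow{N}\Upsilon(-1),
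\end{equation}
where $i$ and $j$ are the maps from the two fibers to $\cX$.

Let $X_0^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of $X_0$. The complex $R\psi\Q_\ell[d]$ is perverse, and its weight-graded pieces are sums of shifted and twisted constant sheaves on the $X_0^{(m)}$. This gives the spectral sequence of Rapoport and Zink, with
\begin{equation}\label{eq:RZ}
E_1=\bigoplus_{m\geq0}\bigoplus_{s=0}^mN^sK_m,\qquad K_m=H^*(X_0^{(m)}).
\end{equation}
The summand $H^j(X_0^{(m)})$ of $K_m$ has total degree $j+m$ and weight $j+2m$. The differential $\partial$ is a signed sum of restriction and Gysin maps. It commutes with $N$ and with line bundles on $\cX$.

Cup product induces a pairing on $E_1$. Line bundles are self-adjoint for it, $N$ is skew-adjoint, and the summands with different $m$ are orthogonal. For $x$ of total degree $i$ we have $\langle\partial x,y\rangle=-(-1)^i\langle x,\partial y\rangle$. Finally,
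\begin{equation}\label{eq:sign}
\langle x,N^my\rangle=\epsilon^m(-1)^{m(m-1)/2}\int_{X_0^{(m)}}xy\qquad(x,y\in K_m),
\end{equation}
where $\epsilon=\pm1$ depends only on conventions and on the parity of $j$. These are the same formulas as over $\mathbb C$; see \cite[\S2]{RZ}, \cite[\S2]{SaiT}, \cite[\S2]{Sai00} and \cite{GN}.

\section{Positivity in characteristic $p$}\label{sec:positivity}

In this section all varieties are over $\kappa$. We construct a real specialization of their cohomology which satisfies the Hodge--Riemann relations. The main input is Deligne's hard Lefschetz theorem \cite{Del80}.

A \emph{polarized variety} $(Y,L)$ is a connected smooth projective variety with an ample rational divisor class. A product carries the sum of the polarizations. A cohomology class is \emph{algebraic} if it is a rational combination of cycle classes. For $d=\dim Y$ and primitive classes $x,y\in\Prim^a(Y)\subset H^a(Y)$, put
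\[\widehat x=\frac{d!}{(d-a)!}\cdot\frac{L^{d-a}x}{\int L^d},\qquad Q(x,y)=(-1)^{a(a+1)/2}\int x\widehat y,\qquad Q(x)=Q(x,x).\]
Thus $\widehat 1$ is the class of a point. Exterior products of primitive classes are primitive, and both $x\mapsto\widehat x$ and $Q$ are multiplicative for them.

\subsection{Excluding imaginary eigenvalues}

A product of $j\leq d$ ample classes is injective on $H^{d-j}(Y)$. To see this, restrict to a smooth complete intersection of multiples of $j-1$ of them and use weak and hard Lefschetz. We apply this fact on projective bundles, a device that goes back to Bloch and Gieseker \cite{BG}.

\begin{lemma}\label{lem:imaginary}
Let $(Z,L)$ be polarized of dimension $e\geq1$, let $D$ be a rational divisor class, and let $u\in\Prim^{e-1}(Z)\otimes\Qlb$. If $Du=zLu$ with $z\in\Q(\sqrt{-1})\setminus\Q$, then $u=0$.
\end{lemma}

\begin{proof}
Replace $D$ by a small rational combination of $D$ and $L$, and rescale both classes. We may then assume that $L\pm D$ are integral and ample, and that $z=t\sqrt{-1}$ with $t\in\Q_{>0}$. Let $h_m$ be the complete symmetric polynomial of degree $m$ in two variables. With $\theta=\arctan t$, the rational number $c_m=h_m(1+z,1-z)$ equals
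\[(1+t^2)^{m/2}\sin((m+1)\theta)/\sin\theta.\]
So there is a least $m\geq2$ with $c_m\leq0$. Put $q=-c_m/c_{m-1}\geq0$.

Let $\tilde L$ and $\tilde D$ be the sums of the pullbacks of $L$ and $D$ to $Z^m$, and let $U=u^{\otimes m}$. Then $\tilde DU=z\tilde LU$ and $\tilde L^{m+1}U=0$. Put $A_\pm=\tilde L\pm\tilde D$. The tautological class $\xi$ on $\PP=\PP(\cO(A_+)\oplus\cO(A_-))$ is ample, and
\[\xi^{j+1}=h_j(A_+,A_-)\,\xi-A_+A_-h_{j-1}(A_+,A_-).\]
It follows that
\[\xi^m(\xi+q\tilde L)U=(c_m+qc_{m-1})\,\xi\tilde L^mU=0.\]
Thus a product of $m+1$ ample classes kills $U$, which has degree $\dim\PP-(m+1)$. Hence $U=0$.
\end{proof}

The next lemma reduces classes of any codimension to divisors.

\begin{lemma}\label{lem:gadget}
Let $(Y,L)$ be polarized of dimension $d$, let $1\leq n\leq d$, and let $\gamma\in H^{2n}(Y)$ be algebraic. Suppose that $0\neq v\in\Prim^{d-n}(Y)\otimes\Qlb$ satisfies $\gamma v=z\widehat v$. Then there are a polarized variety $(Z,\eta)$ of dimension $d-n+1$, a morphism $g:Z\to Y$, and $a,b,c\in\Q_{>0}$, such that $u=g^*v$ is nonzero and primitive, and
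\[\eta u=(a+bz)\,g^*L\cdot u,\qquad Q(u)=c(a+bz)Q(v).\]
In particular $z^2\neq-1$.
\end{lemma}

\begin{proof}
On a projective variety, every class in $K_0$ becomes the class of a vector bundle after adding a trivial bundle. So there is a bundle $E$, of some rank $r+1$, with $\operatorname{ch}E=r+1+m\gamma$ for a nonzero integer $m$ of either prescribed sign. Let $\pi:\PP(E)\to Y$ have tautological class $\zeta$. The Segre classes $s_j=\pi_*\zeta^{r+j}$ are polynomials in $\gamma$ and vanish for $0<j<n$. Choose the sign of $m$ so that $s_n$ is a positive multiple of $\gamma$.

Take an integer $t>0$ such that $\eta=\zeta+tL$ is ample. Then
\[\pi_*\eta^{r+n}=\binom{r+n}{r}t^nL^n+s_n,\qquad\pi_*(\eta^{r+n-1}L)=\binom{r+n-1}{r}t^{n-1}L^n.\]
So for suitable $a,b\in\Q_{>0}$, the class $y=\eta^{r+n-1}(\eta-(a+bz)L)\pi^*v$ has $\pi_*y=0$. Every monomial in $L$ and $\gamma$ of codimension greater than $n$ kills $v$. Hence $\pi_*(\zeta^jy)=0$ for $j>0$ as well, and so $y=0$. In the same way $\eta^{r+n+1}\pi^*v=0$.

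Let $Z\subset\PP(E)$ be a smooth complete intersection of $r+n-1$ very ample multiples of $\eta$. By weak Lefschetz, $u\neq0$ and the Gysin map of $Z$ is injective in degrees above $\dim Z$. Therefore $\eta u=(a+bz)g^*L\cdot u$ and $\eta^2u=0$. The formula for $Q(u)$ follows because $g_*1$ is a positive multiple of $L^{n-1}$. For the last assertion, apply Lemma \ref{lem:imaginary} to $(Z,\eta)$ with $D=g^*L$.
\end{proof}

\subsection{Quasi-algebraic classes}

The operator $\Lambda$ is not known to be algebraic. We adjoin it by a variant of Andr\'e's motivated cycles \cite{And}.

\begin{definition}
A \emph{denominator} is an algebraic class of the form $\sigma_\omega=\widehat\omega\otimes\widehat\omega/Q(\omega)$, where $\omega$ is a primitive class on a polarized variety and $Q(\omega)\neq0$. A class $\alpha$ on a smooth projective variety is \emph{quasi-algebraic} if $\alpha\otimes\sigma_\omega$ is algebraic for some denominator $\sigma_\omega$.
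\end{definition}

Here $\omega$ has even degree, since $Q$ is alternating in odd degree. Up to the order of the factors, $\sigma_{\omega\otimes\omega'}=\sigma_\omega\otimes\sigma_{\omega'}$. So quasi-algebraic classes are stable under sums, products, pullback and pushforward. Those on a point form a $\Q$-algebra $R\subset\Q_\ell$.

\begin{lemma}\label{lem:Lambda}
On a polarized variety $(Y,L)$, the operator $\Lambda$ and the projectors of the Lefschetz decomposition are given by quasi-algebraic correspondences.
\end{lemma}

\begin{proof}
The K\"unneth projectors are algebraic over $\kappa$ \cite{KM}. Hence so are the permutations of the factors of $H^*(Y)^{\otimes r}$, taken without Koszul signs. Let $d=\dim Y>0$, $F=H^{<d}(Y)$, $F'=H^{>d}(Y)$ and $r=\dim F$. Let $\mu:F\to F'$ be the isomorphism equal to $L^{d-i}$ on $H^i$. The operators in the statement are rational polynomials in $L$, $\mu^{-1}$ and the K\"unneth projectors \cite[\S1.4]{Kle}. So it suffices to treat $\mu^{-1}$, which we do by Cramer's rule.

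Let $\omega$ span the line $\bigwedge^rF\subset H^*(Y^r)$ of antisymmetric tensors. It is primitive, because $\Lambda$ preserves $F$ and is nilpotent. The maps $\mu$ and $\sw|_F$ differ by a nonzero rational scalar on each Lefschetz summand. So $\mu^{\otimes r}\omega$, which spans $\bigwedge^rF'$, is a nonzero rational multiple of $\widehat\omega$. Poincar\'e duality between $F$ and $F'$ gives $Q(\omega)\neq0$.

Let $e$ be the projection to $F^{\otimes r}$ followed by antisymmetrization. It is algebraic, and its class is $\pm\widehat\omega\otimes\omega/Q(\omega)$. So the class of $\mu^{\otimes r}e$ is a nonzero rational multiple of $\sigma_\omega$, and $\sigma_\omega$ is a denominator.

Since $\bigwedge^{r+1}F=0$, we have $x\otimes\omega=\sum_{j=1}^r(0\,j)(x\otimes\omega)$ for $x\in F$, where $(0\,j)$ is a transposition. Let $\mu_j$ act by $\mu$ on every factor of $F^{\otimes r}$ except the $j$th. Applying $1\otimes\mu^{\otimes r}$ gives
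\[\mu^{-1}y\otimes\mu^{\otimes r}\omega=\sum_{j=1}^r(0\,j)(y\otimes\mu_j\omega)\qquad(y\in F').\]
Thus $\mu^{-1}\otimes\mu^{\otimes r}e$ is algebraic, as required.
\end{proof}

\begin{proposition}\label{prop:phi}
There is a ring homomorphism $\phi:R\to\R$ with $\phi(Q(\alpha))\geq0$ for every primitive quasi-algebraic class $\alpha$ on every polarized variety.
\end{proposition}

\begin{proof}
Let $\Sigma\subset R$ be the set of all these numbers $Q(\alpha)$. It contains the squares and is closed under products. On $(\PP^1)^4$ with hyperplane classes $H_j$, the class $\beta=(H_1-H_2+H_3-H_4)/2$ is primitive and has $Q(\beta)=1$. Tensoring with powers of $\beta$, we can give any two classes $\alpha,\alpha'$ the same positive degree. Then $Q(\alpha\otimes1+1\otimes\alpha')=Q(\alpha)+Q(\alpha')$. So $\Sigma$ is a preordering of $R$.

We will use the following computation twice. Let $x,y$ be primitive classes of the same even degree $a>0$ on two polarized varieties, and suppose that $Q(x)=t^2Q(y)\neq0$ with $t\in\Qlb$. Then $v=x\otimes1+t(1\otimes y)$ is primitive, and
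\begin{equation}\label{eq:eigen}
(-1)^{a/2}\,\frac{\widehat x\otimes\widehat y}{Q(y)}\cdot v=t^2(\widehat1\otimes\widehat y)+t(\widehat x\otimes\widehat1)=t\widehat v.
\end{equation}

First, $-1\notin\Sigma$. Otherwise there is a primitive $\alpha$ of degree $2j>0$ with $Q(\alpha)=-1$ and $\alpha\otimes\sigma_\omega$ algebraic. Take $x=\alpha\otimes\omega$, $y=\beta^{\otimes j}\otimes\omega$ and $t=\sqrt{-1}$. The class multiplying $v$ in \eqref{eq:eigen} is $\pm\widehat\alpha\otimes\widehat\beta^{\otimes j}\otimes\sigma_\omega$, which is algebraic. This contradicts Lemma \ref{lem:gadget}.

Second, every $s\in R$ lies in $\Sigma$ after adding a rational number. Choose $\omega$ of positive degree such that $\sigma_\omega$ and $s\sigma_\omega$ are algebraic, and take $x=y=\omega$ and $t=1$. By \eqref{eq:eigen}, $\gamma v=s\widehat v$ for $\gamma=\pm s\sigma_\omega$. Let $u=g^*v$ be as in Lemma \ref{lem:gadget}. By Lemma \ref{lem:Lambda} the class $\omega\otimes\omega/Q(\omega)$ is quasi-algebraic, and hence so is the primitive class $u\otimes\omega/Q(\omega)$. The value of $Q$ on it is $2c(a+bs)$, so $s+a/b\in\Sigma$.

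Thus $\Sigma$ is a proper archimedean preordering. Every such preordering is nonnegative under some homomorphism to $\R$ \cite[\S5.4]{Mar}.
\end{proof}

\subsection{A real category of motives}\label{sub:real}

Fix $\phi$. Let $\cM$ be the additive, idempotent complete category generated by the spaces $H^i(Y)$, for $Y$ polarized, with quasi-algebraic correspondences as morphisms. Morphisms preserve the parity of $i$, and traces of endomorphisms lie in $R$. Put $\tau=\phi\circ\Tr$.

Extend $Q$ to $H^i(Y)$ by making the Lefschetz decomposition orthogonal and setting $Q(L^jx,L^jy)=Q(x,y)$. By Lemma \ref{lem:Lambda}, the $Q$-adjoint $f^\dagger$ of a morphism $f$ between sums of such spaces is again a morphism. A block $\Prim^a(Y)\to\Prim^b(Y')$ of $f$ has the form $x\mapsto\sum Q(x_\nu,x)y_\nu$, where $\alpha=\sum x_\nu\otimes y_\nu$ is primitive and quasi-algebraic. Its contribution to $\Tr(f^\dagger f)$ is $Q(\alpha)$. Hence $\tau(f^\dagger f)\geq0$.

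Now extend scalars along $\phi$, divide by the tensor ideal of those $f$ with $\tau(gf)=0$ for all $g$, and split idempotents. This gives a tensor functor
\[\rho:\cM\to\cM_\R.\]
The form $\tau(f^\dagger g)$ is positive definite on the new morphism spaces. These spaces are finite-dimensional, because large Gram determinants already vanish in $R$. So the endomorphism algebras are semisimple, and $\cM_\R$ is a semisimple abelian category, as in \cite{Jan}. The function $\dim M=\tau(\mathrm{id}_M)$ is additive, multiplicative and positive on nonzero objects, and $\rho$ preserves it. The rank of a morphism is the dimension of its image.

\begin{lemma}\label{lem:rank}
For a morphism $f$ of $\cM$ we have $\rk\rho(f)\leq\rk f$. Equality holds if $fgf=f$ for some morphism $g$ of $\cM$.
\end{lemma}

\begin{proof}
We may extend $f$ by zero to sums of spaces $H^i(Y)$. Write the self-adjoint map $\rho(f^\dagger f)$ as $\sum\lambda_je_j$, with distinct real $\lambda_j$ and orthogonal idempotents $e_j$ summing to $1$. Then $\sum\lambda_j^n\tau(e_j)=\phi\Tr((f^\dagger f)^n)$ for all $n\geq0$. So $\tau(e_j)$ is the multiplicity of $\lambda_j$ as a root of $\phi(\det(T-f^\dagger f))$. Thus $\rk\rho(f)=\rk\rho(f^\dagger f)$ is the number of nonzero roots of this polynomial, which is at most $\rk f$. If $fgf=f$, both ranks equal the trace of the idempotent $fg$.
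\end{proof}

To return to vector spaces, take an object $S=H^j(T)$ and put $M_S=\Hom(\rho S,M)$ for $M\in\cM_\R$. These functors are exact and jointly faithful. A pairing $Q(x,by)$, with $b$ a morphism of $\cM$, induces the real pairing $\tau(u^\dagger bu')$. This preserves adjointness of operators, and it turns $(-1)^j$-symmetric pairings into symmetric ones. By construction:
\begin{equation}\label{eq:strata}
\text{every ample class on $Y$ polarizes $(\rho H^*(Y))_S$, for the pairing induced by $(-1)^j\textstyle\int xy$.}
\end{equation}

\section{The real realization of nearby cycles}\label{sec:W}

In this section, varieties are over $\overline k$. We define $W$, study it for semistable varieties, and then descend its properties along alterations.

\subsection{The construction}

For $M\in\DM(\overline k)$, apply $H^w$ to each term of $t\Psi M$. This gives a bounded complex $C_w(M)$ in $\cM$. By the Weil conjectures, its cohomology in degree $i-w$ is $H^{i,w}(M)$.

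\begin{definition}
Put
\[W^{i,w}(M)=H^{i-w}(\rho C_w(M)),\qquad W^i(M)=\bigoplus_wW^{i,w}(M),\]
and $\delta_i(M)=\dim W^i(M)-\dim H^i(M)$. We write $W^i(X)$ and $\delta_i(X)$ when $M=h(X)$, and $W^i_c(U)$ when $M=h_c(U)$.
\end{definition}

The functor $W$ is cohomological, is compatible with tensor products and duals, and carries a natural map $N:W^{i,w}\to W^{i,w-2}$. For smooth projective varieties it therefore has pullbacks, Gysin maps, an action of line bundles and a Poincar\'e pairing. These satisfy every identity that holds for Chow motives. Using Lemma \ref{lem:rank}, we get
\begin{equation}\label{eq:delta}
\delta_i(M)\geq0,\qquad\sum_i(-1)^i\delta_i(M)=0,\qquad\delta_i(X)=\delta_{2\dim X-i}(X).
\end{equation}

\subsection{Semistable varieties}

Let $\cX$ be as in Section \ref{sub:nearby}, and let $L$ be a relatively ample line bundle on it.

\begin{lemma}\label{lem:RZ}
The cohomology of $\rho E_1$ is $W^*(X)$, compatibly with $N$, $L$ and the Poincar\'e pairing.
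\end{lemma}

\begin{proof}
Let $\mathcal H\subset\DM(X_0)$ consist of the finite sums of objects $\one_Z(b)[2b]$, with $Z$ a connected component of some $X_0^{(m)}$. These lie in the heart of the Chow weight structure \cite{Heb}, and each $\one_Z(b)[2b]$ has endomorphism ring $\Q$. By absolute purity, $i^*j_*\one$ lies in the thick subcategory generated by $\mathcal H$. By \eqref{eq:triangle}, so does the cone of $N^n:\Upsilon\to\Upsilon(-n)$ for each $n$. Since $\Upsilon$ is constructible, $N^n=0$ for large $n$, so $\Upsilon$ itself lies in this subcategory.

Hence $\Upsilon$ has a finite weight tower with graded pieces $T^a[-a]$, where $T^a\in\mathcal H$. We may assume that no component of a differential $T^a\to T^{a+1}$ is invertible, since such a component can be cancelled.

Descend the tower to a finite field, realize it, and take perverse cohomology. The resulting spectral sequence starts from the sheaves ${}^pH^j(T^a)$, which are pure of weight $j$. Each $\one_Z$ realizes to a shifted simple perverse sheaf, so the first differential vanishes by our assumption. The later differentials vanish for weight reasons. As $R\psi\Q_\ell[d]$ is perverse, it follows that the tower realizes to its weight filtration.

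So the cohomology of the terms of $f_*T^\bullet$ is the complex \eqref{eq:RZ}, up to rescaling the summand of each stratum. In both complexes the relevant components of $\partial$ and $N$ are nonzero rational multiples of restriction and identity maps, and these components connect all the summands. The scaling factors are therefore rational up to a common scalar, and the two complexes are isomorphic in $\cM$.

Finally, $N$, $L$ and the duality are given by morphisms in $\DM(X_0)$. Such morphisms extend to weight towers, and any extension realizes to the induced map on weight-graded pieces.
\end{proof}

Fix $S$ as in Section \ref{sub:real} and an integer $m\geq0$. For any smooth projective $X$, put
\[V^i(X)=\ker\bigl(N^{m+1}:W^{i,i+m}(X)_S\to W^{i,i-m-2}(X)_S\bigr).\]
This real vector space vanishes unless $i+m$ has the parity of $S$. We give $V(X)=\bigoplus V^i(X)$ the pairing $\pm\langle x,N^my\rangle$. The sign depends only on $S$ and $m$, and is fixed in the next proof, which is the argument of Deligne and Saito \cite[\S4]{GN}.

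\begin{proposition}\label{prop:semistable}
For $X$ and $L$ as in Lemma \ref{lem:RZ}, the maps $N^j:W^{i,i+j}(X)\to W^{i,i-j}(X)$ are isomorphisms, and $L$ polarizes $V(X)$.
\end{proposition}

\begin{proof}
The operators $L$ and $N$ make $(\rho E_1)_S$ a representation of $\mathrm{SL}_2\times\mathrm{SL}_2$. Let $\sw$ be the product of the two Weyl elements. By \eqref{eq:sign} and \eqref{eq:strata}, formula \eqref{eq:inner} defines an inner product, possibly after changing the signs of $N$ and of the pairing. These changes depend only on the parity of $S$. The adjoint of $\partial$ is then $\partial^*=-\sw^{-1}\partial\sw$.

The conjugates of $\partial$ span a quotient of $\R^2\otimes\R^2$. The symmetric square of this representation is $(\operatorname{Sym}^2\otimes\operatorname{Sym}^2)\oplus\R$. The anticommutator kills the first summand, because $\partial^2=0$. So $\partial\partial^*+\partial^*\partial$ commutes with $\mathrm{SL}_2\times\mathrm{SL}_2$. Its kernel, which is $W^*(X)_S$, is therefore a subrepresentation on which \eqref{eq:inner} is positive definite. Both assertions follow.
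\end{proof}

By de Jong's theorem \cite{dJ}, every smooth projective $X$ has an alteration $Z\to X$ such that $Z$ has a projective strictly semistable model. Then $W^*(X)$ is an orthogonal direct summand of $W^*(Z)$, stable under $N$. So for every $X$, the maps $N^j:W^{i,i+j}(X)\to W^{i,i-j}(X)$ are isomorphisms and the pairing on $V(X)$ is perfect and symmetric.

\begin{theorem}\label{thm:key}
Inequality \eqref{eq:key} holds for every smooth projective $X$. In particular, Conjecture \ref{conj} holds for $H^i(X)$ if $\delta_{i-1}(X)=0$.
\end{theorem}

\begin{proof}
Represent $N^j$ by a chain map $f$ from $C=C_{i+j}(h(X))$ to $C'=C_{i-j}(h(X))[2j]$, and put $a=-j$. Define
\[\Phi:C^a\oplus C'^{a-1}\to C^{a+1}\oplus C'^a,\qquad(x,y)\mapsto(\partial x,fx-\partial y).\]
Both before and after applying $\rho$, we have
\[\dim\ker H^a(f)=\dim\ker\Phi-\dim C'^{a-1}-\rk\partial_C^{a-1}+\rk\partial_{C'}^{a-1}.\]
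After applying $\rho$ the left side is zero. By Lemma \ref{lem:rank}, applying $\rho$ does not decrease any of the first three terms on the right, taken with their signs. It decreases the last term by at most $\dim W^{i-1,i-j}(X)-\dim H^{i-1,i-j}(X)$. Summing over $j$ gives \eqref{eq:key}.

For the second assertion, hard Lefschetz and Poincar\'e duality show that $H^{i,i+j}(X)$ and $H^{i,i-j}(X)$ have the same dimension.
\end{proof}

\subsection{Descent along alterations}

An ample class does not remain ample on an alteration, so positivity needs a further argument. We use ideas of McMullen \cite{McM} and of de Cataldo and Migliorini \cite{dCM}. A \emph{real ample class} is a positive real combination of ample line bundles.

\begin{theorem}\label{thm:HR}
For every smooth projective $X$, every real ample class polarizes $V(X)$.
\end{theorem}

\begin{proof}
Call a variety \emph{good} if it has this property. Points are good. Let $d\geq1$, and assume that all smooth projective varieties of dimension less than $d$ are good.

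\medskip\noindent\emph{Step 1. If $\dim Z=d$ and one ample line bundle $\eta$ polarizes $V(Z)$, then $Z$ is good.}
Write a real ample class as $L=\sum c_jD_j$, with $c_j>0$, each $D_j$ a smooth very ample divisor, and $D_1$ a multiple of $\eta$. Suppose that $x\in V^i(Z)$, $i<d$, is killed by $L^{d-i}$. Each $x|_{D_j}$ is then primitive, and
\[0=\langle x,L^{d-i}x\rangle_Z=\sum c_j\langle x,L^{d-1-i}x\rangle_{D_j}.\]
By (HR) on the $D_j$ we get $x|_{D_1}=0$. So $\eta x=0$, and $x=0$. This proves (HL) for all real ample classes, and (HR) follows along the segment from $\eta$ to $L$.

\medskip\noindent\emph{Step 2. If $Z$ is good of dimension $d$, so is its blow-up $\tilde Z$ along a smooth center $B$.}
Let $c=\operatorname{codim}B$, and let $-\xi$ be the exceptional divisor. The blow-up formula gives $V(\tilde Z)=V(Z)\oplus\bigoplus_{j=1}^{c-1}\xi^jV(B)$. For $\eta$ ample on $Z$ and small $\varepsilon>0$, the class $\eta+\varepsilon\xi$ is ample. Rescale the $j$th summand by $\varepsilon^{j-c/2}$ and let $\varepsilon\to0$. The operator $\eta+\varepsilon\xi$ and the pairing converge to those of the orthogonal sum of $V(Z)$ and $V(B)\otimes H^*(\PP^{c-2},\R)$, where the second summand has its degree raised by $2$ and its pairing negated. This limit is polarized. So $\eta+\varepsilon\xi$ polarizes $V(\tilde Z)$ for small $\varepsilon$, and Step 1 applies.

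\medskip
Let $Z$ be good of dimension $e\leq d$, with a nef class $L$ defining the filtration $P$. Call $(Z,L)$ \emph{adapted} if there is an ample class $\eta=aL-\sum c_jD_j$ with $c_j>0$ and $D_j$ smooth divisors. If $L$ is nef and big, then $(Z,L)$ becomes adapted after blow-ups along smooth centers, by Kodaira's lemma, resolution of singularities and Step 2.

\medskip\noindent\emph{Step 3. If $(Z,L)$ is adapted and $b\geq1$, then restriction $\gr_bV(Z)\to\bigoplus_j\gr_{b+1}V(D_j)$ is injective.}
Source and target are sums of strings with the same center $e+b$. So it suffices to consider an $L$-primitive element $y$ of the kernel. Since $L$ preserves $P$, the map $\eta$ on $\gr V(Z)$ is restriction to the $D_j$ followed by $-c_j$ times the Gysin maps. Hence $\eta y=0$.

By Theorem \ref{thm:relative}, $y=\eta^by_0$ for some $y_0\in\gr_{-b}V^i(Z)$ that is primitive for both $L$ and $\eta$. The restriction of $y_0$ to $\gr_{1-b}V(D_j)$ is killed by $\eta^b$, so it is also primitive for both. With $s=e-b-i$ we have
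\[\langle y_0,\eta^bL^sy_0\rangle_Z+\sum c_j\langle y_0,\eta^{b-1}L^sy_0\rangle_{D_j}=a\langle y_0,\eta^{b-1}L^{s+1}y_0\rangle_Z=0,\]
because $P_{-b}\perp P_{b-2}$. By Theorem \ref{thm:relative} all terms on the left have the same sign, so $y_0=0$.

\medskip
Now fix $X$ of dimension $d$ with an ample line bundle $L$.

\medskip\noindent\emph{Step 4. For every morphism $g:Z\to X$ with $Z$ good of dimension at most $d$, we have $g^*V(X)\subset P_0V(Z)$.}
We use induction on $\dim Z$, the case of a point being clear. We may blow up $Z$ along smooth centers, since $V(Z)$ is a direct summand of $V(\tilde Z)$ over $\R[L]$. If $g$ is not generically finite, we may therefore assume that it factors through a resolution of $g(Z)$, and the claim follows by induction. Otherwise $g^*L$ is big, and we may assume that $(Z,g^*L)$ is adapted. For $x\in V(X)$, induction gives $x|_{D_j}\in P_0V(D_j)$. By Step 3, $g^*x$ cannot have a nonzero leading term in $\gr_bV(Z)$ with $b\geq1$.

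\medskip\noindent\emph{Step 5. $X$ is good.}
By de Jong's theorem, Proposition \ref{prop:semistable} and Steps 1 and 2, there is an alteration $g:Z\to X$ with $(Z,g^*L)$ adapted. The $\R[L]$-module $V(X)$ is a direct summand of $V(Z)$. By Step 4 its strings have center at most $d$. By Poincar\'e duality they all have center $d$, which is (HL).

Let $x\in V^i(X)$ be primitive and nonzero. Its class $\bar x\in\gr_0V(Z)$ is nonzero and $L$-primitive. By Step 4, $\eta x|_{D_j}\in P_2V(D_j)$. So $\eta\bar x\in\gr_2V(Z)$ restricts to zero in each $\gr_3V(D_j)$, and $\eta\bar x=0$ by Step 3. Theorem \ref{thm:relative} with $b=0$ now gives (HR) for $x$. Step 1 finishes the proof.
\end{proof}

\subsection{Lefschetz theorems}

The following argument is modeled on the Akizuki--Nakano identity.

\begin{proposition}\label{prop:Artin}
Let $X$ be smooth and projective of dimension $n$. Let $D_1,\dots,D_r$ be smooth divisors meeting transversally, such that $L=\sum a_jD_j$ is ample for some $a_j\in\Q_{>0}$. Put $D_I=\bigcap_{j\in I}D_j$. Then the complex
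\[0\to W^i(X)\to\bigoplus_{|I|=1}W^i(D_I)\to\dots\to\bigoplus_{|I|=r}W^i(D_I)\to0\]
is exact at the terms with $i+|I|<n$. Consequently $W^i_c(X\setminus\bigcup D_j)=0$ for $i<n$.
\end{proposition}

\begin{proof}
It suffices to prove exactness for $V$, for every $S$ and $m$. Give $\bigoplus_IV(D_I)$ the sum of the pairings, weighted by $\prod_{j\in I}a_j$. By Theorem \ref{thm:HR}, formula \eqref{eq:inner} defines an inner product on it. Let $\theta$ be the differential. Its transpose $\gamma$ for the pairing is an alternating sum of $a_j$ times Gysin maps. The self-intersection formula gives $\theta\gamma+\gamma\theta=L$.

The operator $h$ acts on $V^i(D_I)$ by $i+|I|-n$. Both $\theta$ and $\gamma$ commute with $L$ and raise $h$ by $1$. So their adjoints for the inner product are
\[\theta^*=\sw^{-1}\gamma\sw=[\Lambda,\gamma],\qquad\gamma^*=-\sw^{-1}\theta\sw=-[\Lambda,\theta].\]
Taking the commutator of $\Lambda$ with $\theta\gamma+\gamma\theta=L$ gives
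\[\theta\theta^*+\theta^*\theta=\gamma\gamma^*+\gamma^*\gamma-h.\]
This is positive definite where $h<0$, which proves exactness. The last assertion follows because $h_c(X\setminus\bigcup D_j)$ is filtered with graded pieces $\bigoplus_{|I|=s}h(D_I)[-s]$.
\end{proof}

The proposition also holds for $H^i$, by Artin vanishing and the degeneration at $E_2$ of the weight spectral sequence over $\mathbb C$.

\begin{corollary}\label{cor:Lefschetz}
Let $Y\subset X$ be a smooth zero locus of an ample vector bundle $E$. Then $W^i(X)\to W^i(Y)$ is bijective for $i<\dim Y$ and injective for $i=\dim Y$. In particular $\delta_i(Y)=\delta_i(X)$ for $i<\dim Y$.
\end{corollary}

\begin{proof}
We use the standard reduction to a hypersurface. Let $c=\rk E$. The section defines an ample divisor on $\PP(E)$, whose complement $U$ is a bundle of affine spaces of dimension $c-1$ over $X\setminus Y$. A log resolution of this divisor puts $U$ in the setting of Proposition \ref{prop:Artin}. Hence $W^i_c(X\setminus Y)\cong W_c^{i+2c-2}(U)$ vanishes for $i+2c-2<\dim X+c-1$, that is, for $i\leq\dim Y$. The same argument applies to $H^i$.
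\end{proof}

\section{Weight-monodromy for zero loci and for subvarieties of abelian varieties}\label{sec:WM}

We can now prove the theorems of the introduction. We treat general ambient varieties first, and then specialize to abelian varieties.

\subsection{Tight varieties}

\begin{definition}
A Chow motive or a smooth projective variety over $\overline k$ is \emph{tight} if all of its numbers $\delta_i$ vanish.
\end{definition}

Tight varieties satisfy Conjecture \ref{conj}, by Theorem \ref{thm:key}. By \eqref{eq:delta}, $X$ is tight as soon as $\delta_i(X)=0$ for $i<\dim X$. Tight motives are stable under sums, direct summands, Tate twists and tensor products.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $w^+$ and $w^-$ be the total dimensions of the even and odd parts of $W^*(X)$. Since $W$ is symmetric monoidal, computing traces of permutations shows that $W^*(\mathbb S_\lambda h(X))$ has the same dimension as $\mathbb S_\lambda$ of a super vector space of dimension $(w^+|w^-)$. The latter vanishes exactly when $w^+\leq b^+$ and $w^-\leq b^-$ \cite[Corollaire 1.9]{Del02}. So if $\mathbb S_\lambda h(X)=0$, then $X$ is tight.

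If $h(X)$ is finite-dimensional, so is $\mathbb S_\lambda h(X)$, and a finite-dimensional motive with no cohomology is zero \cite[\S7]{Kim}. Finally, the cohomology of a smooth proper variety is a direct summand of that of a smooth projective one, by Chow's lemma and resolution.
\end{proof}

\begin{lemma}\label{lem:low}
For every smooth projective $X$ we have $\delta_0(X)=\delta_1(X)=0$.
\end{lemma}

\begin{proof}
After an alteration we may assume that $X$ is semistable. By Lemmas \ref{lem:rank} and \ref{lem:RZ}, it suffices to find, for each differential $f$ of $E_1$ leaving total degree $0$ or $1$, an algebraic $g$ with $fgf=f$.

One of these differentials is $H^1(X_0^{(0)})\to H^1(X_0^{(1)})$, which comes from a homomorphism of Picard varieties. Poincar\'e reducibility provides $g$ as a homomorphism up to isogeny, and such homomorphisms are induced by algebraic correspondences \cite[Appendix to \S2]{Kle}. Each of the others maps a sum of groups $H^0$ to a sum of groups $H^0$ and $H^2$, through fundamental classes and divisor classes. Here $g$ exists because homological and numerical equivalence agree in codimension at most $1$.
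\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We show that every member of $\mathcal C$ is tight. Curves and surfaces are tight by Lemma \ref{lem:low}. Abelian varieties have finite-dimensional motives \cite[Example 9.1]{Kim}, so they are tight by the proof of Theorem \ref{thm:D}. If $X$ has a smooth projective model, then $E_1$ has no differentials, so $X$ is tight. The operations in (2) produce sums, summands, twists and tensor products of the given motives. The operation in (3) preserves tightness by Corollary \ref{cor:Lefschetz}.
\end{proof}

\subsection{Subvarieties of abelian varieties}

Part (1) of Theorem \ref{thm:A} is a special case of Theorem \ref{thm:C}. For part (2) we must allow divisors that are not ample.

\begin{lemma}\label{lem:divisors}
If $D_1,\dots,D_r$ are smooth divisors meeting transversally in an abelian variety $A$, then $Z=\bigcap D_j$ is tight.
\end{lemma}

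\begin{proof}
We use induction on $r$. Let $B$ be the identity component of the stabilizer of $\sum D_j$, and let $A'$ be a complementary abelian subvariety. Under the isogeny $B\times A'\to A$, the divisor $D_j$ pulls back to $B\times D_j'$. The divisor $\sum D_j'$ has finite stabilizer, so it is ample. Since $B\times\bigcap D_j'$ surjects onto $Z$, we may assume that $\sum D_j$ is ample.

For $i<\dim Z$, the complex of Proposition \ref{prop:Artin} is then exact everywhere, both for $W^i$ and for $H^i$. So $\sum_I(-1)^{|I|}\delta_i(D_I)=0$, and $\delta_i(Z)=0$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
Let $s=(s',s_1,\dots,s_r)$ cut out $Y$. Each $s_j$ is nonzero, so $L_j^{\otimes2}$ is globally generated. Replacing $s_j$ by $s_j^2$, we may assume that $E$ is globally generated.

We now follow the last part of Scholze's proof of \cite[Theorem 9.6]{Sch}. By a theorem of Huber \cite[Theorem 3.6(a)]{Hub}, $Y$ has an open analytic neighborhood in $A$ with the same geometric $\ell$-adic cohomology as $Y$. Choose a section of $E$ over $k$ that is general in the Zariski sense and close to $s$. Its zero scheme $Y'$ lies in this neighborhood. By Bertini's theorem, $Y'$ is a smooth zero locus of $E'$ on a transversal intersection of $r$ smooth divisors. So $Y'$ is tight, by Lemma \ref{lem:divisors} and Corollary \ref{cor:Lefschetz}.

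We obtain a Galois-equivariant ring map $H^*(Y)\to H^*(Y')$, compatible with restriction from $A$. The class of $Y'$ is the top Chern class of $E$, which is a positive multiple of the class of $Y$. Evaluating on the top power of an ample class, we see that the ring map multiplies the Poincar\'e pairing by a nonzero constant. It is therefore split injective as a map of Galois representations, and $Y$ inherits Conjecture \ref{conj} from $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $d=\dim Y$ and $Y_n=[n]^{-1}(Y)\subset A$. Then $Y_n\to Y$ is \'etale of degree $n^{2g}$, and
\[H^i(Y_n)\otimes\Qlb=\bigoplus_\chi H^i(Y_{\overline k},\mathcal L_\chi).\]
Fix a very ample class $\Theta$ on $A$. Let $Z_0\subset\dots\subset Z_d=Y_n$ be successive smooth hyperplane sections for $\Theta$. Their Euler characteristics are
\[e(Z_j)=\int_{Y_n}c(T_{Y_n})\Bigl(\frac{\Theta}{1+\Theta}\Bigr)^{d-j}.\]
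The tangent bundle of $Y_n$ is pulled back from $Y$, and $\Theta$ is numerically equivalent to $n^{-2}[n]^*\Theta$. Hence $e(Z_j)=O(n^{2g-2})$ for $j<d$.

Corollary \ref{cor:Lefschetz} gives $\dim W^i(Z_j)\leq\dim W^i(Z_i)$ for $i\leq j$. Together with duality and \eqref{eq:delta}, this yields
\[\dim W^j(Z_j)\leq|e(Z_j)|+2\sum_{i<j}\dim W^i(Z_i).\]
So $\dim W^i(Y_n)=O(n^{2g-2})$ for $i<d$. By \eqref{eq:delta}, $\delta_i(Y_n)=O(n^{2g-2})$ for all $i$.

By \eqref{eq:key}, there are only $O(n^{2g-2})$ characters for which one of the maps $N^j$ has a kernel. If neither $\chi$ nor $\chi^{-1}$ is among them, Poincar\'e duality shows that all these maps are bijective for $\chi$.
\end{proof}

\begin{example}\label{ex}
Let $A=A_1\times A_2$ with $\dim A_1=2$ and $\dim A_2\geq3$. Suppose that the geometric N\'eron--Severi group of $A$ is rationally spanned by polarizations $\theta_1,\theta_2$ of the factors. Let $E_0$ be a rank two bundle on $A_1$ with $c_1=0$ and $c_2>0$. For large $m$, the bundle $E=E_0\otimes\cO(m\theta_1+m\theta_2)$ on $A$ is ample and globally generated. The zero scheme $Y$ of a general section is smooth and connected, of dimension at least $3$. Its class is $m^2(\theta_1+\theta_2)^2+c\,\theta_1^2$ with $c>0$. This binary form is definite, so no nonzero multiple of it is a product of two divisor classes. Thus $Y$ is not a set-theoretic complete intersection in $A$, while Theorem \ref{thm:A} applies to it.
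\end{example}

\begin{remark}\label{rem:gap}
Theorem \ref{thm:B} does not say whether the trivial character is exceptional. Showing that it never is would prove Conjecture \ref{conj} in full. Indeed, given a smooth $X\subset\PP^n$, choose a finite surjection $A\to\PP^n$ from an abelian variety. The preimage of a general translate of $X$ is a smooth subvariety of $A$ that surjects onto $X$.

Our method stops short of this because $\rho$ kills numerically trivial correspondences. We cannot rule out that this lowers the rank of a differential of $E_1$. The first missing statement is that $\delta_2(X)=0$ for every threefold $X$, which would give the conjecture for $H^3$ of all smooth proper varieties.
\end{remark}

\end{document}
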